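\documentclass[a4paper,oneside,12pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{conjecture}{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{{\rm e}}
\newcommand{\I}{{\rm i}}
\newcommand{\PP}{\mathbb P}
\newcommand{\La}{\Lambda}
\newcommand{\lr}{\leftrightarrow}

\title{The Fateev--Zamolodchikov point of the planar $\Z_N$ model is massless}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In 1982 V.~Fateev and A.~Zamolodchikov found, for every $N$, a self-dual spin
model with $\Z_N$ symmetry on the square lattice, which is predicted to be
critical. We prove that its two-point function with free boundary conditions
tends to zero, is bounded from below by a power of the distance, and is not
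summable. To our knowledge this was open for all $N\ge5$. The proof sums a half
of the discrete Cauchy--Riemann relations for a parafermionic observable over a
box, as Duminil-Copin and Smirnov did for the self-avoiding walk. We place the
source of the observable in the bulk, where it produces a disorder variable.
\end{abstract}

\section{Introduction}

R.~Potts \cite{Potts} studied generalizations of the Ising model in which a spin
points in one of $N$ equally spaced directions. For $N\ge5$ such models are
expected to display discontinuous transitions, massless phases, and a special
critical point where the two meet. This paper is about that point.

Fix $N\ge2$ and set $\omega=\e^{2\pi\I/N}$. A configuration on a finite graph
$\Gamma$ assigns to each vertex $v$ an element $s_v$ of $\Z_N=\Z/N\Z$, or
equivalently a \emph{spin} $\sigma_v=\omega^{s_v}$. Its probability is
proportional to the product of $W(s_u-s_v)$ over the edges $uv$, where the
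\emph{Fateev--Zamolodchikov weight} $W$ is given by
\begin{equation}\label{weight}
W(0)=1,\qquad
\frac{W(k+1)}{W(k)}=\frac{\sin\frac{(4k+1)\pi}{4N}}{\sin\frac{(4k+3)\pi}{4N}}.
\end{equation}
Write $\langle\cdot\rangle_\Gamma$ for the expectation and
$G_\Gamma(u,v)=\langle\sigma_u\bar\sigma_v\rangle_\Gamma$. Let $\La_L$ be the
subgraph of $\Z^2$ spanned by $\{-L,\dots,L\}^2$. The \emph{two-point function}
with free boundary conditions is
\[
G(x):=\lim_{L\to\infty}G_{\La_L}(x,0).
\]
The limit exists by monotonicity, see Lemma~\ref{lem:ginibre} below.

Fateev and Zamolodchikov \cite{FZ82} obtained \eqref{weight} as a self-dual
solution of the star-triangle relation. They later proposed \cite{ZF85} that the
model is critical and is described by the $\Z_N$ parafermionic conformal field
theory. Finite-size numerics \cite{Alcaraz} and the Bethe Ansatz \cite{Albertini}
support this prediction. Self-duality alone does not imply it: the Potts model
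with $N\ge5$ states has exponentially decaying correlations in the free state at
its self-dual point \cite{DGHMT}.

The weight \eqref{weight} gives the critical Ising model for $N=2$ and the
critical three-state Potts model for $N=3$, treated in \cite{DC12,DST}. For $N=4$
it gives a self-dual Ashkin--Teller model, which can be studied through the
six-vertex model, see \cite{Lis,GL}. These works rest on positively associated
representations, and we know of no counterpart for $N\ge5$. The massless phase of
Fr\"ohlich and Spencer \cite{FS} concerns other weights and large $N$. We prove
that the correlation length is infinite for every $N$.

\begin{theorem}\label{theorem}
For every $N\ge2$, the two-point function at the Fateev--Zamolodchikov point
satisfies
\[
\lim_{|x|\to\infty}G(x)=0\qquad\text{and}\qquad\sum_{x\in\Z^2}G(x)=+\infty .
\]
Moreover, there is $c=c(N)>0$ such that $G(x)\ge c\,|x|^{-160}$ for all $x\ne0$.
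\end{theorem}

The exponent $160$ is very far from the predicted one. The theorem concerns the
free state: we do not prove that the magnetization with fixed boundary conditions
vanishes.

Our starting point is the idea by which Duminil-Copin and Smirnov \cite{DS}
computed the connective constant of the honeycomb lattice. A parafermionic
observable obeys too few linear relations to be determined by them, but adding
them up over a domain still yields an exact identity for boundary correlations.
For the weight \eqref{weight}, local relations of this kind were found by
Rajabpour and Cardy \cite{RC}. The work closest to ours is \cite{DC12}, where the
susceptibility of the critical random-cluster model with $1\le q\le 4$ is shown to
be infinite. There the source of the observable is on the boundary, and for $q>3$
the argument passes through the universal cover of the punctured plane.

We put the source at the center of the box instead, and attach a disorder variable
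to it so that the observable is single-valued. The local relation then fails on
exactly one edge, by a multiple of a disorder variable of charge two. Therefore
spin correlations cannot be small while this variable is large. On the other hand,
we show that it is large when spin correlations are small.

Section 2 defines the observable and establishes the local relation.
Theorem~\ref{theorem} is proved in Section 3, and Section 4 lists what remains
conjectural. We set $\zeta=\e^{\I\pi/4N}$, so that $\omega=\zeta^8$. The letters
$c$ and $C$ denote positive constants depending only on $N$, and $\|\cdot\|$ is
the sup-norm.

\section{Parafermionic observable}

We first collect the properties of $W$ that will be needed.

\begin{lemma}\label{lem:weight}
The function $W$ is positive, even, $N$-periodic, and non-increasing on
$\{0,\dots,\lfloor N/2\rfloor\}$. Furthermore,
\begin{gather}
W(k+1)\,(\zeta^3\omega^k-\zeta^{-3})=W(k)\,(\zeta\omega^k-\zeta^{-1}),
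\label{recursion}\\
\widehat W(j):=\sum_{k\in\Z_N}W(k)\,\omega^{jk}=\sqrt N\,W(j),\label{selfdual}\\
\log W(k)={\rm const}+\sum_{j=1}^{N-1}J_j\cos\frac{2\pi jk}N
\quad\text{with all }J_j>0.\label{ferro}
\end{gather}
\end{lemma}

\begin{proof}
The ratio $r(k)$ in \eqref{weight} is positive and $N$-periodic. It satisfies
$r(-1-k)=1/r(k)$, and $r(k)\le1$ when $0<2k+1\le N$. This gives the first
sentence. Writing the sines as exponentials gives \eqref{recursion}.

Multiply \eqref{recursion} by $\omega^{jk}$ and sum over $k$ to get
\[
\zeta^{-5}\omega^{-j}\widehat W(j+1)-\zeta^{-3}\omega^{-j}\widehat W(j)
=\zeta\widehat W(j+1)-\zeta^{-1}\widehat W(j).
\]
After multiplication by $\zeta^2\omega^j$, this is \eqref{recursion} for
$\widehat W$. Hence $\widehat W$ is a positive multiple of $W$, and Parseval's
identity fixes the factor.

The expansion $\log|2\sin t|=-\sum_{p\ge1}\cos(2pt)/p$ yields
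\[
\log r(k)=-\sum_{p\ge1}\frac2p\sin\frac{\pi p(2k+1)}N\sin\frac{\pi p}{2N}
=\sum_{p\ge1,\ N\nmid p}
\frac{\cos\frac{2\pi p(k+1)}N-\cos\frac{2\pi pk}N}{2p\cos\frac{\pi p}{2N}}.
\]
Each residue class of $p$ modulo $2N$ contributes a convergent alternating series.
Combining the classes $j$ and $2N-j$, we obtain \eqref{ferro} with
\[
J_j=\frac1{2\cos\frac{\pi j}{2N}}\int_0^1\frac{t^{j-1}-t^{2N-j-1}}{1+t^{2N}}\,dt>0.
\qedhere
\]
\end{proof}

A \emph{twist} on a finite graph $\Gamma=(V,E)$ is an integer-valued antisymmetric
function $A$ on oriented edges. We write $1_{uv}$ for the twist equal to $1$ on
$(u,v)$ and to $0$ on all other edges. For a function $X$ of the spins, set
\[
Z[A;X]=\sum_sX(s)\prod_{uv\in E}W\big(s_u-s_v+A(u,v)\big),\qquad
Z[A]=Z[A;1],\qquad Z=Z[0].
\]
Ratios $Z[A]/Z$ are the \emph{disorder variables} of \cite{FK}. Given
$\phi:V\to\Z$, let $d\phi(u,v)=\phi(u)-\phi(v)$. The substitution
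$s\mapsto s-\phi$ shows that
\begin{equation}\label{gauge}
Z[A+d\phi;\sigma_u\bar\sigma_v]=\omega^{\phi(v)-\phi(u)}Z[A;\sigma_u\bar\sigma_v].
\end{equation}
Expanding each weight in Fourier series and using \eqref{selfdual}, we find
\begin{equation}\label{flows}
Z\Big[A;\prod_v\sigma_v^{q_v}\Big]
=N^{|V|-|E|/2}\sum_{j:\ {\rm div}j=q}\ \prod_{e\in E}W(j_e)\,\omega^{-j_eA_e},
\end{equation}
where $j$ runs over $\Z_N$-valued flows. In particular, expectations of monomials
in the spins are non-negative, and
\begin{equation}\label{diamagnetic}
|Z[A;\sigma_u\bar\sigma_v]|\le Z\cdot G_\Gamma(u,v).
\end{equation}
If $\Gamma$ is planar and connected, divergence-free flows are the gradients of
configurations on the dual graph $\Gamma^*$. This gives the Kramers--Wannier
duality: if $A$ equals $k$ on the edges crossing a dual path from $f$ to $f'$, all
oriented from its left to its right, and vanishes elsewhere, then
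\begin{equation}\label{duality}
Z[A]/Z=\langle\sigma_f^k\bar\sigma_{f'}^k\rangle_{\Gamma^*}.
\end{equation}

For the rest of this section, $\Gamma=\La_L$ with $L\ge1$. For any face
$f=(x+\frac12,y+\frac12)$ of $\Z^2$, let $D_f$ be the twist equal to $1$ on the
edges of $\La_L$ going from $(i,y)$ to $(i,y+1)$ with $i\le x$, and to $0$ on all
other edges. These are the edges crossed by the ray going left from $f$. We
abbreviate $D=D_{(1/2,1/2)}$ and set
\[
M_L:=Z[2D]/Z.
\]
Let $B$ be the twist equal to $-1$ on the edges going from $(i,0)$ to $(i,1)$ with
$i\ge1$, and to $0$ on all other edges.

\begin{definition}
For a vertex $z$ of $\La_L$ and one of the four faces $f$ of $\Z^2$ around it, the
\emph{parafermionic observable} is
\[
F(z,f)=\kappa(z,f)\,\frac{Z[B+D_f;\sigma_z\bar\sigma_0]}Z .
\]
The phase $\kappa(z,f)$ equals $\zeta^3,\zeta,\zeta^{-1},\zeta^{-3}$ when $f$ lies
respectively to the NE, NW, SW, SE of $z$. It is multiplied by an additional
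factor $\omega^{-1}$ when $z=(i,0)$ with $i\ge1$ and $f$ lies to the NE or NW of
$z$.
\end{definition}

For an oriented edge $(u,v)$ with the face $f$ on its right and the face $f'$ on
its left, put $\delta F(u,v)=F(u,f)-F(u,f')$.

\begin{lemma}\label{lem:relation}
For every edge $uv$ of $\La_L$,
\begin{equation}\label{relation}
\delta F(u,v)+\delta F(v,u)=
\begin{cases}
\zeta^3(\omega^{-1}-1)\,M_L&\text{if $uv$ joins $(0,0)$ to $(1,0)$,}\\
0&\text{otherwise.}
\end{cases}
\end{equation}
\end{lemma}

\begin{proof}
Let $A$ be any twist. Apply \eqref{recursion} with $k=s_u-s_v+A(u,v)$, multiply by
$\sigma_v\bar\sigma_0$ and by the weights of the other edges, and sum over $s$:
\begin{multline}\label{edge}
\zeta^3\omega^{A(u,v)}Z[A+1_{uv};\sigma_u\bar\sigma_0]
-\zeta^{-3}Z[A+1_{uv};\sigma_v\bar\sigma_0]\\
=\zeta\omega^{A(u,v)}Z[A;\sigma_u\bar\sigma_0]-\zeta^{-1}Z[A;\sigma_v\bar\sigma_0].
\end{multline}
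Write $\Psi_{\rm NE}(z)$ for $Z[B+D_f;\sigma_z\bar\sigma_0]/Z$ with $f$ to the NE
of $z$, and similarly for the other directions.

Suppose first that $v$ is above $u$. Let $f$ and $f'$ be the faces to the east and
to the west of the edge, so that $D_f=D_{f'}+1_{uv}$. With $A=B+D_{f'}$, identity
\eqref{edge} reads
\[
\omega^{B(u,v)}\big(\zeta^3\Psi_{\rm NE}(u)-\zeta\Psi_{\rm NW}(u)\big)
+\big(\zeta^{-1}\Psi_{\rm SW}(v)-\zeta^{-3}\Psi_{\rm SE}(v)\big)=0.
\]
Since $\omega^{B(u,v)}$ is exactly the additional factor in $\kappa$, this is
\eqref{relation}.

Suppose now that $u=(x,y)$ and $v=(x+1,y)$. Let $f$ and $f'$ be the faces below and
above the edge, and let $\phi$ be the indicator of $\{(i,y):i\le x\}$. Then
$D_{f'}+1_{uv}=D_f+d\phi$. Take $A=B+D_{f'}$, which vanishes on $uv$, and apply
\eqref{gauge} to the left-hand side of \eqref{edge}, noting that $\phi(u)=1$ and
$\phi(v)=0$. After multiplication by $\zeta^2$ we get
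\[
\omega^{\phi(0)}\big(\zeta^{-3}\Psi_{\rm SE}(u)-\zeta^{-1}\Psi_{\rm SW}(v)\big)
-\zeta^3\Psi_{\rm NE}(u)+\zeta\Psi_{\rm NW}(v)=0.
\]
If $\phi(0)=0$, none of the four phases has the additional factor, and this is
\eqref{relation}. Otherwise $y=0$ and $x\ge0$, and we divide by $\omega$. For
$x\ge1$ the last two terms acquire precisely the additional factor, and we obtain
\eqref{relation} again. For $x=0$ the phase at $u=0$ has no such factor, so that
\[
\delta F(u,v)+\delta F(v,u)=\zeta^3(\omega^{-1}-1)\,\Psi_{\rm NE}(0).
\]
Finally, $B+D=2D-d\psi$, where $\psi$ is the indicator of the rows $y\le0$. Hence
$\Psi_{\rm NE}(0)=Z[B+D]/Z=M_L$ by \eqref{gauge}.
\end{proof}

\begin{remark}
Away from the source, \eqref{relation} is the relation of \cite{RC}. There are
about twice as many values of $F$ as there are edges, so it amounts to a half of
the Cauchy--Riemann equations. For $N=2$, bulk sources were used by Hongler and
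Smirnov \cite{HS}. The term left at the source is in the spirit of the commutation
relations for non-local currents, see \cite{BL,IW}.
\end{remark}

\section{Proof of Theorem~\ref{theorem}}

\paragraph{Summation over a box.}
Let $\partial\La_L$ be the set of vertices $z$ with $\|z\|=L$. Adding up the local
relations gives an inequality from which the complex phases have disappeared.

\begin{lemma}\label{lem:box}
For every $L\ge1$,
\begin{equation}\label{box}
\sum_{z\in\partial\La_L}G_{\La_L}(z,0)\ \ge\ \sin\frac\pi N\cdot M_L .
\end{equation}
\end{lemma}

\begin{proof}
Sum \eqref{relation} over all edges of $\La_L$, and group the terms
$\delta F(z,v)$ according to $z$. The terms in each group telescope. Their sum is
zero if $z\notin\partial\La_L$, and is a difference of two values $F(z,\cdot)$ if
$z\in\partial\La_L$. By \eqref{diamagnetic}, such a difference has modulus at most
$2G_{\La_L}(z,0)$. The total has modulus $2\sin(\pi/N)M_L$.
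\end{proof}

For $N=2$ we have $M_L=1$, and \eqref{box} is a classical property of the critical
Ising model. In general $M_L$ has to be bounded from below, for which we need two
tools.

\paragraph{Correlation inequalities.}
The first assertion below is due to Ginibre \cite{Ginibre}. The second is the
analogue of an inequality of Regev and Stephens-Davidowitz \cite{RSD}. Both follow
from Ginibre's duplication, which we recall.

\begin{lemma}\label{lem:ginibre}
Let $V$ be finite and $\theta=2\pi s/N$. Consider the probability measure on
$\Z_N^V$ proportional to $\exp\sum_aK_a\cos(a\cdot\theta)$, where the sum is over
finitely many $a\in\Z^V$ and $K_a\ge0$. Write
$\langle a\rangle=\langle\e^{\I a\cdot\theta}\rangle=\langle\cos(a\cdot\theta)\rangle$.
Then $\langle a\rangle$ is non-decreasing in every $K_b$, and
\[
\langle a+b\rangle\langle a-b\rangle\ge\langle a\rangle^2\langle b\rangle^2 .
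\]
\end{lemma}

\begin{proof}
Two independent samples can be realized as $\theta=\xi+\eta$ and
$\theta'=\xi-\eta$, where the coordinates of $\xi$ and $\eta$ lie in
$\frac\pi N\Z/2\pi\Z$ and the pair $(\xi,\eta)$ has weight
\[
\mathbf 1\big\{\xi\equiv\eta\ {\rm mod}\ \tfrac{2\pi}N\big\}\,
\exp\sum_a2K_a\cos(a\cdot\xi)\cos(a\cdot\eta).
\]
This kernel is even in each argument, and expanding the exponential shows that it
is positive semi-definite. Thus $(g,h)=\mathbb E[g(\xi)h(\eta)]$ is a positive
semi-definite form on real functions. The derivative of $\langle a\rangle$ in
$K_b$ is the covariance of $\cos(a\cdot\theta)$ and $\cos(b\cdot\theta)$. It equals
$2(g,g)\ge0$, where $g(\xi)=\sin(a\cdot\xi)\sin(b\cdot\xi)$.

Next, with $g_a(\xi)=\cos(a\cdot\xi)$, we have
$\langle a\rangle\langle b\rangle=(g_{a+b},g_{a-b})$, and in particular
$\langle a\rangle=(g_a,g_a)$. The Cauchy--Schwarz inequality concludes the proof.
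\end{proof}

The lemma applies to our model by \eqref{ferro}. Correlations therefore increase
when edges are added, and also when vertices are identified, which is the limit of
an infinite coupling. It follows that $G$ is well defined and has the symmetries of
$\Z^2$, and that $G_\Gamma(u,v)\le G(u-v)$ for every finite subgraph $\Gamma$ of
$\Z^2$. The second inequality of the lemma gives
\begin{equation}\label{gluing}
G(x+y)\ge G(x)^2G(y)^2 .
\end{equation}
Adding $z$ to its mirror image, we deduce, with $e_1=(1,0)$, that
\begin{equation}\label{axis}
G(2\|z\|e_1)\ge G(z)^4 .
\end{equation}

Let $\La_L^{\rm w}$ be the \emph{wired box}, obtained from $\Z^2$ by merging all
vertices outside $\La_L$ into a single vertex $\partial$ and discarding the loops.
The magnetization $m_L:=G_{\La_L^{\rm w}}(0,\partial)$ decreases to a limit $m$.
The dual of $\La_L$ is a wired box, all of whose inner vertices are within
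sup-distance $L$ of $(\frac12,\frac12)$. Hence \eqref{duality} and
Lemma~\ref{lem:ginibre} with $a=b$ yield
\begin{equation}\label{Mm}
M_L\ge m_L^4 .
\end{equation}

\paragraph{Reflection clusters.}
The second tool is Wolff's representation \cite{Wolff}; see \cite{CP} for arguments
of the kind used in the next lemma. Fix an integer $k$, and let $\rho(s)=k-s$ and
$\varepsilon(s)={\rm sign}\,\sin\frac{\pi(2s-k)}N$, so that
$\varepsilon(\rho s)=-\varepsilon(s)$. Split the weight as
\[
W(s-t)=w_0(s,t)+w_1(s,t),\qquad w_0(s,t)=\min\{W(s-t),W(\rho s-t)\}.
\]
This defines a joint law $\PP_k$ of the spins and of a set of \emph{open} edges, in
which closed edges have weight $w_0$ and open edges have weight $w_1$.

The function $w_0$ is unchanged when $\rho$ is applied to either argument, and
$w_1$ is unchanged when $\rho$ is applied to both. Thus applying $\rho$ to the
spins of an open cluster preserves the weight. Moreover, $W(j)$ is a
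non-decreasing function of $\cos\frac{2\pi j}N$, and
\[
\cos\tfrac{2\pi(s-t)}N-\cos\tfrac{2\pi(\rho s-t)}N
=2\sin\tfrac{\pi(2s-k)}N\,\sin\tfrac{\pi(2t-k)}N .
\]
Therefore the ends of an open edge have the same non-zero value of $\varepsilon$.
We write $u\lr v$ if $u$ and $v$ are joined by an open path.

\begin{lemma}\label{lem:clusters}
For distinct vertices $u,v$ of a finite graph $\Gamma$, all $k$, and all
$j\not\equiv0$ modulo $N$,
\[
\langle\sigma_u^j\bar\sigma_v^j\rangle_\Gamma\le N G_\Gamma(u,v),\qquad
\PP_k(u\lr v)\le NG_\Gamma(u,v),\qquad
\PP_1(u\lr v)\ge c\,G_\Gamma(u,v).
\]
\end{lemma}

\begin{proof}
Let $p$ be the law of $s_v-s_u$, which is even. Take $0\le i\le N/2-1$ and use the
representation with $k=2i+1$. Then $\varepsilon(0)=-1$ and $\varepsilon(i+1)=1$. On
the event $\{s_u=0,s_v=i+1\}$ the two vertices thus lie in different clusters, and
reflecting the cluster of $v$ maps this event into $\{s_u=0,s_v=i\}$. Hence
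$p(i+1)\le p(i)$.

It follows that $p$ is a constant plus a non-negative combination of the
indicators of arcs $\{-i,\dots,i\}$ with $2i+1<N$. The first Fourier coefficient of
such an indicator is $\sin\frac{(2i+1)\pi}N/\sin\frac\pi N\ge1$, and all its
Fourier coefficients have modulus at most $N$. This proves the first inequality.

Now let $k$ be arbitrary and expand $\varepsilon(s)=\sum_j\varepsilon_j\omega^{js}$.
Reflecting the cluster of $v$ when it does not contain $u$, and then using the
$\Z_N$ symmetry, we get
\[
\PP_k(u\lr v)=\langle\varepsilon(s_u)\varepsilon(s_v)\rangle_\Gamma
=\sum_j|\varepsilon_j|^2\langle\sigma_u^j\bar\sigma_v^j\rangle_\Gamma .
\]
All terms are non-negative, $\varepsilon_0=0$, and $\sum_j|\varepsilon_j|^2\le1$.
For $k=1$ we have $\varepsilon_1\ne0$, because $\varepsilon$ is the sign of a
non-zero first harmonic. The other two inequalities follow.
\end{proof}

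\paragraph{Lower bounds on the disorder variable.}
We give two bounds on $M_L$. The first comes from self-duality.

\begin{lemma}\label{lem:square}
For every $L\ge1$, we have $m_L\ge c/L$, and hence $M_L\ge cL^{-4}$.
\end{lemma}

\begin{proof}
Let $n=2L+2$. In the grid $\{0,\dots,n\}\times\{1,\dots,n\}$, merge the left column
into a vertex $\alpha$ and the right column into a vertex $\beta$, and discard the
loops. Call this graph $\Gamma$, and let $p$ be the law of $s_\alpha-s_\beta$.

Flows of strength $j$ from $\alpha$ to $\beta$ are gradients of configurations on
the faces, where the outer face is split into a top and a bottom part whose values
differ by $j$. The graph formed by these faces is a rotated copy of $\Gamma$. By
\eqref{flows}, $\widehat p(j)=\langle\sigma_\alpha^j\bar\sigma_\beta^j\rangle_\Gamma$
is therefore proportional to $p(j)$, and Parseval's identity gives
$\widehat p=\sqrt N\,p$. Consequently
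\[
\sum_{j\ne0}\langle\sigma_\alpha^j\bar\sigma_\beta^j\rangle_\Gamma=Np(0)-1=\sqrt N-1,
\]
and Lemma~\ref{lem:clusters} implies $\PP_1(\alpha\lr\beta)\ge c$.

An open path from $\alpha$ to $\beta$ visits one of the $n$ vertices $v$ of the
middle column. For each of them, add the missing edges touching $v+\La_L$ and merge
all vertices outside this box. This shows that $G_\Gamma(v,\alpha)\le m_L$. Thus
$c\le\sum_v\PP_1(v\lr\alpha)\le nNm_L$, and \eqref{Mm} completes the proof.
\end{proof}

The second bound says that summable correlations force the disorder variable to
stay away from zero. (For related statements about quantum chains, see
\cite{Levin}.) Clusters control twists by reflections, and we pass to rotations by
composing two reflections.

\begin{lemma}\label{lem:slit}
If $\sum_xG(x)<\infty$, then $\liminf_{L\to\infty}M_L>0$.
\end{lemma}

\begin{proof}
Choose $R\ge1$ such that $4N\sum_{\|y\|\ge R/2}G(y)\le\frac18$, and let $L\ge R$.
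Let $\Gamma$ be $\La_L$ without the edges touching the vertices $(i,0)$ with
$|i|<R$, and write $Z'$ for partition functions on $\Gamma$. The \emph{cut} is the
set of edges from $(i,0)$ to $(i,1)$ with $i\le-R$. For a map $\tau$ of $\Z_N$ of
the form $s\mapsto k\pm s$, let $T(\tau)$ be the factor by which the partition
function changes when $W(s_u-s_v)$ is replaced by $W(\tau s_u-s_v)$ on every edge
of the cut, $u$ being its lower end.

First let $\tau=\rho$ be the reflection $s\mapsto k-s$, and expand both partition
functions over the set of open edges. Call an open cycle \emph{odd} if it contains
an odd number of edges of the cut. If there is no odd cycle, there is a set $Y$ of
vertices such that an open edge belongs to the cut exactly when it has one end in
$Y$ and one outside. Applying $\rho$ to the spins of $Y$ shows that such a set of
open edges contributes equally to both partition functions. All other
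contributions are non-negative, so
\[
T(\rho)\ge1-\PP_k(\text{there is an odd cycle}).
\]

Every cycle crosses the line at height $\frac12$ an even number of times. An odd
cycle therefore joins a vertex $(r,0)$ with $r\ge R$ to a vertex $(r',0)$ with
$r'\le-R$. The cluster of $(r,0)$ then contains at least $r/2$ vertices whose
sup-distance from $(r,0)$ is between $r/2$ and $r$. By Markov's inequality and
Lemma~\ref{lem:clusters},
\[
\PP_k(\text{there is an odd cycle})
\le\sum_{r\ge R}\frac{2N}r\sum_{r/2\le\|y\|\le r}G(y)
\le4N\sum_{\|y\|\ge R/2}G(y)\le\frac18 .
\]

We now use the symmetry of $\Gamma$ with respect to the horizontal axis. For a
configuration $t$ on this axis, let $h(t)$ be the product of the weights of the
edges lying on it. Let $Z^+(t)$ be the partition function, given $t$, of the edges
having an end above the axis. Put $g=\sqrt h\,Z^+$, so that $Z'=\sum_tg(t)^2$. Let
$U_\tau$ apply $\tau$ to the spins at $(i,0)$ with $i\le-R$. It leaves $h$
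unchanged, so
\[
T(\tau)=\frac1{Z'}\sum_tg(t)\,g(U_\tau t)=1-\frac{\|g\circ U_\tau-g\|_2^2}{2\|g\|_2^2}.
\]
For a reflection, we have just shown that
$\|g\circ U_\rho-g\|_2\le\frac12\|g\|_2$. The rotation $\tau(s)=s+2$ is a product
of two reflections, and composition with $U_\rho$ is an isometry. The triangle
inequality gives $\|g\circ U_\tau-g\|_2\le\|g\|_2$, that is,
$Z'[2D]/Z'=T(\tau)\ge\frac12$.

Fewer than $6R$ edges were removed from $\La_L$. Restoring them, we find
$M_L\ge\frac12(\min W/\max W)^{6R}$, which does not depend on $L$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem}]
We begin with the divergence of $\sum_xG(x)$. If the sum were finite,
Lemmas~\ref{lem:box} and \ref{lem:slit} would bound $\sum_{\|z\|=L}G(z)$ away from
zero for all large $L$. Summing over $L$ would give a contradiction.

Next we prove the power-law bound. By Lemmas~\ref{lem:box} and \ref{lem:square},
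one of the $8L$ vertices of $\partial\La_L$ satisfies $G(z)\ge cL^{-5}$. Then
\eqref{axis} gives $G(2Le_1)\ge cL^{-20}$, and the same holds in the other three
directions. Any $x\ne0$ can be written as $(2a,0)+(0,2b)+w$ with $a,b\in\Z$ and
$w\in\{0,1\}^2$, and $G(w)>0$ by \eqref{flows}. Two applications of \eqref{gluing}
yield $G(x)\ge c|x|^{-160}$.

It remains to show that $G$ tends to zero. Since $G(x)\le m_L$ for $x\notin\La_L$,
this is clear if $m=0$. Assume that $m>0$. By \eqref{axis} it suffices to prove
that $G(re_1)\to0$.

Work in $\La_L^{\rm w}$ with $\sigma_\partial=1$. Let $I=\{1,\dots,r\}\times\{0\}$,
and let $A$ equal $1$ on the edges going up from $I$ and $0$ on all other edges.
The dual of $\La_L^{\rm w}$ is a box with free boundary conditions, so
\eqref{duality} gives
\[
G(re_1)=\lim_{L\to\infty}Z[A]/Z .
\]
Define $h$, $Z^+$ and $g$ for this graph as in the proof of Lemma~\ref{lem:slit},
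and let $U$ add $1$ to $s_v$ for every $v\in I$. Only two factors of $h$ are
changed by $U$, hence
\[
Z[A]=\sum_th(t)Z^+(t)Z^+(Ut)\le C\sum_tg(t)g(Ut),\qquad Z=\sum_tg(t)^2 .
\]
Set $S=\frac1r\sum_{v\in I}\sigma_v$, and let $\mathcal E$ be the event
$|S-m|<m\sin\frac\pi N$. Since $U$ multiplies $S$ by $\omega$, the configurations
$t$ and $Ut$ cannot both belong to $\mathcal E$. We split the sum accordingly and
apply the Cauchy--Schwarz and Chebyshev inequalities:
\[
\frac{Z[A]}Z\le2C\,\PP(\mathcal E^c)^{1/2}
\le\frac{2C}{m\sin\frac\pi N}\,\big\langle|S-m|^2\big\rangle^{1/2}.
\]

Fix $K$ and take $L\ge r+K$. By monotonicity, $\langle\sigma_v\rangle\ge m$ for
$v\in I$. If $u,v\in I$ and $\|u-v\|\ge2K+2$, merging all vertices outside
$u+\La_K$ and $v+\La_K$ with $\partial$ makes these two boxes independent, so that
$\langle\sigma_u\bar\sigma_v\rangle\le m_K^2$. Therefore
\[
\big\langle|S-m|^2\big\rangle\le m_K^2-m^2+\frac{4K+3}r .
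\]
Letting $L$, then $r$, and finally $K$ tend to infinity, we obtain $G(re_1)\to0$.
\end{proof}

\begin{remark}
By Lemma~\ref{lem:ginibre}, the theorem also constrains other $\Z_N$ models. If all
couplings in \eqref{ferro} are increased, the susceptibility stays infinite. If
they are decreased and kept non-negative, the free state has no long-range order.
Read through \eqref{duality}, the power-law bound says that a domain wall of length
$r$ in the wired box costs a free energy $O(\log r)$ in the infinite-volume limit.
The surface tension at the Fateev--Zamolodchikov point therefore vanishes.
\end{remark}

\section{Conjectures}

Theorem~\ref{theorem} rules out the behavior of the Potts model with $N\ge5$
states, whose free state has a finite correlation length at the transition. It does
not show that the free and wired states coincide.

\begin{conjecture}\label{conj:m}
For every $N$, the wired magnetization $m$ at the Fateev--Zamolodchikov point
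vanishes.
\end{conjecture}

If the conjecture failed, \eqref{box} and \eqref{Mm} would give
$\sum_{\|z\|=L}G(z)\ge\sin(\pi/N)\,m^4$ for every $L$. It would thus be enough to
prove that $m>0$ forces $G(x)=o(1/|x|)$. For the random-cluster model, a stronger
implication is established in \cite{DST} by renormalizing crossing probabilities.
That argument uses the fact that a circuit of closed edges decouples its interior
from its exterior, which is false in general for reflection clusters.

The conformal field theory of \cite{ZF85} predicts the true rate of decay.

\begin{conjecture}
As $|x|\to\infty$,
\[
G(x)=|x|^{-\frac{2(N-1)}{N(N+2)}+o(1)} .
\]
\end{conjecture}

For $N=2$ the exponent is the Ising value $1/4$. According to this prediction, the
left-hand side of \eqref{box} should grow with $L$ while the right-hand side tends
to zero for $N\ge3$. The loss comes from discarding the phases of $F$ on the
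boundary. Recovering them would presumably require the other half of the
Cauchy--Riemann equations in the scaling limit.

\end{document}
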